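# The Dolbeault geometric Langlands correspondence for $\mathrm{GL}_r$ in coprime weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fourier–Mukai duality for the $\mathrm{GL}_r$ Hitchin system over the whole Hitchin base, including the nilpotent cone, whenever one of the two degrees is prime to $r$. This proves the Dolbeault geometric Langlands conjecture of Pădurariu and Toda in all weights prime to $r$. It also proves the categorical form of Hausel–Thaddeus mirror symmetry. The kernel is a maximal Cohen–Macaulay extension of the Poincaré bundle, constructed using Hodge modules.

## 1. Introduction

Let $C$ be a smooth projective complex curve of genus $g\ge2$ with canonical bundle $K$, and let $r\ge2$. The Hitchin base $B=\bigoplus_{i=1}^rH^0(K^i)$ has dimension $N=r^2(g-1)+1$. It parametrizes spectral curves $\Sigma_b\subset S=T^*C$, which are smooth over an open set $B^{\rm sm}$.

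Let $\mathfrak M_d$ be the classical stack of semistable Higgs bundles of rank $r$ and degree $d$. If $\gcd(r,d)=1$, then $\mathfrak M_d\cong M_d\times B\mathbb G_m$, where $M_d$ is a smooth symplectic variety. Over $B^{\rm sm}$, the *Poincaré bundle* is the Deligne pairing $\langle\mathcal E,\mathcal F\rangle$ of two universal spectral line bundles.

Let $\mathbb T(d)_w\subset D^b(\mathfrak M_d)$ be the reduced quasi-BPS category of weight $w$ (§2.2). It is equivalent to $D^b(M_d)$ when $\gcd(r,d)=1$.

**Theorem.** *Let $e$ be prime to $r$ and let $d$ be arbitrary.*

1. *The Poincaré bundle extends to a maximal Cohen–Macaulay sheaf $\overline P$ on $\mathfrak M_d\times_BM_e$, flat over $M_e$.*
2. *After a twist by a line bundle on $\mathfrak M_d$, this sheaf is the kernel of a $B$-linear equivalence $D^b(M_e)\simeq\mathbb T(d)_e$.*

**Corollary.**

(a) *If $d$ and $e$ are prime to $r$, then $D^b(M_e)\simeq D^b(M_d)$ over $B$.*

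(b) *For every $\chi$ and every $w$ prime to $r$, there is a $B$-linear equivalence*
$$\operatorname{IndCoh}(\mathrm{Higgs}_{\mathrm{GL}_r}(w)^{\rm ss})_{-\chi}\simeq\operatorname{IndL}(\mathrm{Higgs}_{\mathrm{GL}_r}(\chi))_w .$$

(c) *If $\chi$ or $w$ is prime to $r$, then $\mathbb T(w)_{-\chi}\simeq\mathbb T(\chi)_w$.*

(d) *Let $d,e$ be prime to $r$. Let $\check M_d$ be the $\mathrm{SL}_r$ Higgs moduli space and $\hat M_e$ the $\mathrm{PGL}_r$ Higgs orbifold. Let $\alpha$ be the Brauer class on $\hat M_e$ of the universal projective bundle at a point of $C$. Then $D^b(\hat M_e,\alpha^{-d})\simeq D^b(\check M_d)$.*

Part (b) is the equivalence conjectured in [PT2, Conjecture 1.1], and in [T3, Conjecture 1.1] for the surface $T^*C$, in these weights. Part (c) settles [PT1, Conjecture 1.4] completely when $r$ is a prime power. Part (d) is the categorical form of the mirror symmetry of [HT].

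We do not prove (b) when $\gcd(r,w)>1$. We also do not treat other surfaces or compatibility with Hecke operators.

**Previous results.** Fourier–Mukai duality was known for smooth spectral curves [DP1], for integral ones [A], and for fine compactified Jacobians of reduced ones [MRV]. Toda proved a version of the limit-category conjecture over the curves that are integral or have type A singularities [T1, T2]. On non-reduced curves, the kernel was known when one of the two Higgs fields is generically regular [Li, Fa].

Over the whole base, the known results in genus $g\ge2$ concern rank two, with $K$ replaced by a line bundle of degree greater than $2g$. They are Li's kernel [Li], the equivalences of [PT1], and a theorem announced in [T3]. For $K$ itself, (d) was known for Hodge numbers [GWZ] and for topological K-theory [GS]. In rank two it was also known for 2-periodic categories up to deformation [PT1].

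**Method.** We take the classical limit of the Drinfeld–Laumon construction of automorphic sheaves [L1, FGV], twisted by $e/r$. Coprimality makes every extension in that construction clean. Saito's theory then shows that the limit is Cohen–Macaulay (CM). This is checked at the Higgs bundles fixed by scaling, and spreads to all others by semicontinuity. It remains to identify the limit over smooth spectral curves.

To prove the equivalence, we bound the support of the Ext complex by Arinkin's method [A]. We then deform the kernel to the de Rham moduli space, which contains no complete curve. This forces the support to be the diagonal.

That Hodge theory should link the two Langlands correspondences is an idea of Donagi and Pantev [DP2]. Ginzburg [G] used Hodge modules to prove that the normalized isospectral commuting variety is CM. Quantized Fourier–Mukai kernels are used for a different purpose in [MSY].

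## 2. Setting and cited results

### 2.1. Higgs bundles

Write $M=M_e$ and $\mathfrak M=\mathfrak M_d$. Put $\kappa=2g-2$ and $d_0=\kappa\binom r2$. Fix $p\in C$ and a trivialization of $K_p$.

Tensoring by $\mathcal O(p)$ changes $d$ by $r$ and does not affect the Theorem. So we may assume that $d=d_0+n$ with $n\gg0$. Then every bundle underlying a point of $\mathfrak M$ has all Harder–Narasimhan (HN) slopes greater than $2r\kappa$.

Let $\mathrm{Bun}$ be the stack of all bundles $E$ of rank $r$ and degree $d$ with this property. It equals $[R/G]$, where the smooth variety $R$ parametrizes $E$ with a basis of $\operatorname{Hom}(K^{r-1},E)$. Here $G=\mathrm{GL}_m$ and $m=n-N+1\ge3$.

Let $\mu:T^*R\to\mathfrak{sl}_m^*$ be the moment map. Then $\mathfrak M$ is open in the Higgs stack $\mathfrak H=[\mu^{-1}(0)/G]$. We use the following standard facts.

**(F1)** The scheme $\mu^{-1}(0)$ is a complete intersection cut out by $\mu$, and is flat over $B$ [L2, BD]. Its semistable part has a good quotient $\overline M$, projective over $B$.

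**(F2)** The map $\mathfrak H\to B$ is smooth at line bundles on spectral curves. These are dense in the fibre over any reduced curve [N, §4.16].

The curves $2\Sigma_1+\Sigma_2$, with $\Sigma_i$ of degree $r_i$ over $C$ and $r_1\geq1$, form a family of dimension at most $(r_1^2+r_2^2)(g-1)+2\le N-2$. So by (F1), (F2) and Serre's criterion, $\mathfrak H\times_BM$ is normal. It is irreducible because its generic fibre over $B$ is.

**(F3)** The locus in $B$ where the geometric genera of the components of $(\Sigma_b)_{\rm red}$ sum to $a$ has dimension at most $a$. This is the Severi inequality on a symplectic surface, applied to each component.

**(F4)** Stable $\lambda$-connections twisted by $\mathcal O(p)^{e/r}$ have a fine quasi-projective moduli space $\mathbf M$, smooth over $\mathbb A^1_\lambda$, with zero fibre $M$. Every other fibre is biholomorphic to an affine character variety, so it contains no complete curve [HT].

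**(F5)** Every $F\in M$ has a limit when its Higgs field is scaled to zero. A fixed point of scaling is the associated graded of a polarized complex variation of Hodge structure twisted by $\mathcal O(p)^{e/r}$ [Si].

### 2.2. Quasi-BPS categories

Let $\Lambda$ be the line bundle with fibre $(\det E)_p$. Let $\nu$ be a cocharacter of $G$ fixing a semistable point $x\in\mu^{-1}(0)$ over $y\in R$. Let $a_i$ be its weights on $T_yR$.

An object of $D^b(\mathfrak M)$ can be regarded as an equivariant complex on an open subset of $T^*R$. It lies in $\mathbb T(d)_w$ if, for all such $x$ and $\nu$, the weights of its derived fibre at $x$ lie in
$$\tfrac wr\operatorname{wt}_\nu\Lambda+\Big[-\tfrac12\textstyle\sum|a_i|,\ \tfrac12\sum|a_i|\Big].\tag{1}$$
This is the weight condition of [T3, §2.2], for the regularization given by the derived fibre of $\mu^{-1}(0)\to T^*R$ at $x$.

We use the following result of Pădurariu and Toda: [PT1, Theorem 1.2], and [PT2, §1.4] for indecomposability.

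**(F6)** If $\gcd(r,d,w)=1$, then $\mathbb T(d)_w$ is indecomposable, and is proper and Calabi–Yau over $B$. Thus $\operatorname{RHom}(A,A')$ is a perfect complex on $B$ with dual $\operatorname{RHom}(A',A)[N]$.

When $\gcd(r,d)=1$, condition (1) only prescribes the central weight, and (F6) is Serre duality and connectedness of $M_d$. In that case the Theorem needs neither [PT1, PT2] nor §7.

### 2.3. Twisted sheaves

Let $\mathcal X$ be a stack with a line bundle $\Lambda$. A *twisted* constructible complex is a complex on the gerbe of $r$-th roots of $\Lambda$ on which $\mu_r$ acts by $\zeta\mapsto\zeta^{-e}$. Tensoring by $\Lambda^{e/r}$ identifies twisted D-modules with modules over $\mathcal D(\Lambda^{e/r})$. Their associated graded sheaves are ordinary sheaves on $T^*\mathcal X$.

On stacks of coherent sheaves on $C$ we always take $\Lambda=(\det)_p$, which is multiplicative in exact sequences. On $C^n$ we take $\Lambda=\mathcal O(p)^{\boxtimes n}$.

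**Lemma 2.1.** *Suppose $\mathbb G_m\to\operatorname{Aut}(x)$ acts on $\Lambda_x$ with weight $k$, where $0<k<r$. Then every twisted complex has zero stalk at $x$.*

*Proof.* The identity component of $\{(t,u):u^r=t^k\}$ acts trivially on the stalk cohomology. It meets $\mu_r$ nontrivially, and $\mu_r$ acts by a faithful character. ∎

An open immersion $j$ whose complement consists of such points is *clean*: $j_!=j_*$ on twisted complexes. This functor is then perverse t-exact.

### 2.4. Hodge modules

"Hodge module" means polarized pure complex Hodge module, with left D-module conventions. On a smooth stack it means a compatible system on smooth charts. All our direct images are representable, so they are computed on charts. Write $\operatorname{gr}$ for the associated graded of the Hodge filtration. We use the following facts on a smooth variety $X$ [Sa1, Sa2, SS].

**(H1)** $\operatorname{gr}\mathcal N$ is a CM sheaf of pure dimension $\dim X$ on $T^*X$.

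**(H2)** The minimal extension of a polarized variation on a smooth locally closed subvariety is a Hodge module. Hodge modules are preserved by smooth pullback, external product, and tensor product with a polarized variation, with the evident filtrations.

**(H3)** For projective $f:X\to X'$, the filtered direct image is strict and its cohomology modules are Hodge modules. Its associated graded is the derived pull-push of $\operatorname{gr}\mathcal N\otimes\omega_f$ along $T^*X\leftarrow X\times_{X'}T^*X'\to T^*X'$ [L3].

**(H4)** Let $x$ be a local coordinate and $V^\bullet$ the V-filtration, with $x\partial_x-\alpha$ nilpotent on $\operatorname{gr}_V^\alpha$. Then $x:F_kV^\alpha\to F_kV^{\alpha+1}$ is bijective for $\alpha>-1$, and $\partial_x:F_k\operatorname{gr}_V^\alpha\to F_{k+1}\operatorname{gr}_V^{\alpha-1}$ is bijective for $\alpha<0$. The graded pieces of the monodromy filtration on $\operatorname{gr}_V^\alpha$ are Hodge modules on $\{x=0\}$.

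## 3. The twisted Laumon construction

Let $Y$ be the stack of pairs $(E,s)$ with $E\in\mathrm{Bun}$ and $0\ne s:K^{r-1}\to E$. Thus
$$Y=[Y'/G],\qquad Y'=R\times(\mathbb C^m\setminus0),\qquad \dim Y=n.$$
Let $Y^0$ be the smooth stack of pairs $(V,s)$, where $V$ is any bundle of rank $r$ and degree $d_0$, and $0\neq s:K^{r-1}\to V$. Let $\mathrm{Coh}$ be the stack of torsion sheaves of length $n$ on $C$.

Let $\mathcal H$ classify $(E,s)\in Y$ together with a subsheaf $V\subset E$ of colength $n$ containing $s$. Put $Q=E/V$. We have maps
$$Y^0\times\mathrm{Coh}\xleftarrow{\ a\ }\mathcal H\xrightarrow{\ b\ }Y .$$
The map $a$ is smooth of relative dimension $rn$, since its fibres are open in $\operatorname{Ext}^1(Q,V)$. The map $b$ is a relative Quot scheme, so it is projective.

Let $O'\subset Y^0$ be the smooth locally closed substack where the HN flag $V_1\subset\dots\subset V_r$ has quotients $V_i/V_{i-1}\cong K^{r-i}$. The extensions $V_{i+1}/V_{i-1}$ have classes $c_i\in H^1(K)=\mathbb C$, defined up to scalars. They are the equations of a normal crossings divisor in $O'$.

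The group $\operatorname{Ext}^1(V/V_i,V_i)$ is one-dimensional and is detected by $c_i$. So the complement $O$ of this divisor is a single point, the oper bundle. Equivalently, $O$ classifies flags with specified isomorphisms $V_i/V_{i-1}\cong K^{r-i}$ for which all $c_i=1$. The deepest stratum is the split pair $y_0=(K^{r-1}\oplus\dots\oplus\mathcal O,\ s)$.

The bundle $\Lambda$ is trivial on $O$. Let $\mathcal W$ be the twisted Hodge module on $Y^0$ obtained by minimal extension of the rank one twisted local system on $O$.

**Lemma 3.1.** *As a perverse sheaf, $\mathcal W$ is extended by zero from $O$. Its characteristic cycle contains the conormal to $y_0$ with multiplicity one.*

*Proof.* Let $(V,s)\in\overline O\setminus O$. By Lemma 2.1, it suffices to find a splitting $V=V'\oplus V''$ with $s$ in $V'$ and $V''\ne0$.

Let $\mu_1\ge\dots\ge\mu_r$ be the HN slopes of $V$, and put $t_i=\mu_i-(r-i)\kappa$. By semicontinuity, all initial partial sums of the $t_i$ are nonnegative, and their total is zero.

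Suppose $\mu_j-\mu_{j+1}>\kappa$ for some $j$, and take the largest such $j$. By Serre duality, $V$ splits at this step. The sequence $t_{j+1},\dots,t_r$ is nondecreasing with nonpositive sum, so $t_{j+1}\le0$. Hence $\mu_{j+1}<(r-1)\kappa$, and $s$ lies in the first summand.

Otherwise the whole sequence $t_i$ is nondecreasing, so it vanishes. Then $(V,s)\in O'$ and some $c_i$ is zero. So $V$ splits at $V_i$.

Finally, near $y_0$ the sheaf $\mathcal W$ is the extension by zero of a rank one local system across a normal crossings divisor in $O'$. Every stratum therefore has multiplicity one. ∎

**Proposition 3.2.** *The functor $\mathsf A(\mathcal L)=b_*a^*(\mathcal W\boxtimes\mathcal L)[rn]$ sends twisted perverse sheaves on $\mathrm{Coh}$ to twisted perverse sheaves on $Y$. The same holds with an additional factor $C^n$ on both sides.*

*Proof.* We use a variant of Laumon's tower [L1, FGV]. The additional factor plays no role.

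For $1\le k\le r$, let $\overline{\mathcal Y}_k$ classify pairs $(E_k,\ s_k:K^{k-1}\to E_k)$. Here $E_k$ is a coherent sheaf of rank $k$ and degree $n+\kappa\binom k2$ with $\operatorname{Ext}^1(K^{r-1},E_k)=0$. Let $j_k:\mathcal Y_k\hookrightarrow\overline{\mathcal Y}_k$ be the locus where $s_k$ is injective. Then $Y$ is open in $\mathcal Y_r$.

If $s_k$ is not injective, it lands in the torsion of $E_k$. Scaling a locally free complement to the torsion fixes $s_k$ and acts on $\Lambda$ with weight $k$. So $j_k$ is clean for $k<r$.

Let $Z_k$ classify $(E_{k+1},s_{k+1})\in\mathcal Y_{k+1}$ together with a map $s_k:K^{k-1}\to E_k:=E_{k+1}/K^k$, such that the pullback of the extension along $s_k$ has class $1\in H^1(K)$. The projection $v_k:Z_k\to\mathcal Y_{k+1}$ is affine. The projection $u_k:Z_k\to\overline{\mathcal Y}_k$ is smooth, since its fibres are open in affine hyperplanes of $\operatorname{Ext}^1(E_k,K^k)=\operatorname{Hom}(K^{k-1},E_k)^*$.

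Let $\mathcal L_1$ be the perverse pullback of $\mathcal L$ along the smooth cokernel map $\mathcal Y_1\to\mathrm{Coh}$, and set
$$\mathcal L_{k+1}=v_{k!}\,u_k^*\,j_{k!}\mathcal L_k[\dim u_k].$$
By cleanness and Artin vanishing, every $\mathcal L_k$ lies in ${}^pD^{\ge0}$.

Over $Y$, the composite correspondence is $\mathcal H\times_{Y^0}O$, via $E_k=E/V_{r-k}$. Base change and Lemma 3.1 give $\mathsf A(\mathcal L)=\mathcal L_r|_Y\in{}^pD^{\ge0}$.

The Verdier dual of $\mathsf A(\mathcal L)$ has the same form, with $e$ replaced by $-e$. So it also lies in ${}^pD^{\ge0}$. ∎

Let $\mathrm{Fl}$ be the smooth stack of torsion sheaves of length $n$ with a complete flag. Let $\mathcal G$ be the direct image of its constant Hodge module on $C^n\times\mathrm{Coh}$. We regard $\mathcal G$ as twisted by $\Lambda^{-1}\boxtimes\Lambda$, which is trivial on $\mathrm{Fl}$.

The map $\mathrm{Fl}\to\mathrm{Coh}$ is small [L1]. Hence $\mathcal G$ is the intersection complex of $C^n\times_{C^{(n)}}\mathrm{Coh}$, and it is $\mathfrak S_n$-equivariant. By Proposition 3.2 and (H3),
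$$\mathcal K=\mathsf A(\mathcal G)$$
is an $\mathfrak S_n$-equivariant twisted Hodge module on $C^n\times Y$. For every twisted local system $\mathcal V$ on $C$,
$$\operatorname{pr}_*(\mathcal V^{\boxtimes n}\otimes\mathcal N)\ \text{ is perverse for }\mathcal N=\mathcal G,\ \mathcal K,\tag{2}$$
where $\operatorname{pr}$ forgets $C^n$. For $\mathcal G$ this is smallness. For $\mathcal K$ it then follows from Proposition 3.2 and the projection formula.

## 4. A Cohen–Macaulay family

Let $\mathcal N$ be $\mathcal G$ or $\mathcal K$. For a Higgs bundle $F$, put
$$\mathcal N[F]=R\operatorname{pr}_*\big(\Omega^\bullet_{C^n}\otimes F^{\boxtimes n}\otimes\operatorname{gr}\mathcal N\,[n]\big)^{\mathfrak S_n}.\tag{3}$$
The differential is the Koszul differential of the total Higgs field along $C^n$.

Identify $T^*C^n$ with $S^n$ by the fibrewise map $-1$. Up to a twist by $\omega_{C^n}$, the Koszul complex is then the derived tensor product over $S^n$ of $\operatorname{gr}\mathcal N$ with the spectral sheaf of $F^{\boxtimes n}$. This spectral sheaf has proper support. So the universal Higgs bundle $\mathcal F$ gives a bounded coherent complex $\mathcal N[\mathcal F]$, whose derived fibres over $M$ are the $\mathcal N[F]$.

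**Proposition 4.1.** *For each smooth chart $X$ of $\mathrm{Coh}$, respectively $Y$, the complex $\mathcal N[\mathcal F]$ on $T^*X\times M$ is a sheaf flat over $M$. Its fibres are CM of pure dimension $\dim X$.*

*Proof.* Suppose $F$ is fixed by scaling. Then $F=\operatorname{gr}\mathcal V$ for a twisted polarized variation $\mathcal V$, by (F5). The complex (3) is the associated graded of the $\mathfrak S_n$-invariant part of the filtered direct image of $\mathcal V^{\boxtimes n}\otimes\mathcal N$. By (2) and (H3), it is the associated graded of a single twisted Hodge module. By (H1), it is a CM sheaf of dimension $\dim X$.

Call $(x,F)\in T^*X\times M$ *good* if, near $x$, the complex $\mathcal N[F]$ is zero or a CM sheaf of dimension $\dim X$ in degree zero. At a good point, $\mathcal N[\mathcal F]$ is a sheaf flat over $M$, by Nakayama's lemma and the local criterion of flatness. So the good locus is open.

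The good locus is invariant under simultaneous scaling of $x$ and $F$, because $\operatorname{gr}\mathcal N$ is graded. Every orbit has a limit at which $F$ is fixed, and such points are good. Hence all points are good. ∎

## 5. Smooth spectral curves

Let $F\in M$ be a line bundle on a smooth spectral curve $\Sigma$, with characteristic polynomial $f$. By the projection formula,
$$\mathcal N[F]=R\operatorname{pr}_*(F^{(n)}\otimes\mathcal N_\Sigma).\tag{4}$$
Here $F^{(n)}$ is the descent of $F^{\boxtimes n}$ to $\Sigma^{(n)}$. The complex $\mathcal N_\Sigma$ lives on the product of $\Sigma^{(n)}$ with the cotangent stack, and depends only on $\Sigma$. This construction works in families over $B^{\rm sm}$.

### 5.1. The sheaf $\mathcal G[F]$

A point of $T^*\mathrm{Coh}$ is a pair $(Q,\theta_Q:Q\to Q\otimes K)$, that is, a sheaf of length $n$ on $S$.

**Lemma 5.1.** *The complex $\mathcal G_\Sigma$ is supported on pairs $(D,Q)$ where $Q$ is an $\mathcal O_\Sigma$-module with cycle $D$. Where $Q$ lies over $n$ distinct points of $C$, the sheaf $\mathcal G[F]$ is the pullback of $F^{(n)}$ to the stack of $\mathcal O_\Sigma$-modules.*

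*Proof.* The second assertion holds because $\mathrm{Fl}\to\mathrm{Coh}$ is an étale $\mathfrak S_n$-cover over that locus.

By (H3) for $\mathrm{Fl}$, on the support of $\mathcal G_\Sigma$ the cycle of $Q$ is $D$. It remains to show that $\mathcal G[F]$ is supported on $\mathcal O_\Sigma$-modules, which is a closed condition.

Consider the stack of sheaves set-theoretically supported on $\Sigma$. In local analytic coordinates with $\Sigma=\{v=0\}$, it classifies commuting matrices $(u,v)$ with $v$ nilpotent. Stratifying by the orbit of $v$ shows that it has pure dimension $0=\dim\mathrm{Coh}$. By Proposition 4.1, the support of $\mathcal G[F]$ is a union of its components.

The punctual summands of $Q$ can be translated independently along $\Sigma$. So at a general point of a component, they lie over distinct points of $C$, none of them branch points. Near such a point $\mathcal G[F]$ is an external product. We may therefore assume that $Q$ is supported at one point. Only the sheet of $\Sigma$ through that point contributes, so we may replace $F$ by $(\mathcal O,d\varphi)$ on a disc.

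If $\varphi=0$, Springer theory identifies $(\operatorname{pr}_*\mathcal G)^{\mathfrak S_n}$ with the constant Hodge module. Its associated graded is supported on $\theta_Q=0$.

In general, the function $\psi=\sum\varphi(x_i)-\operatorname{tr}(\varphi|_Q)$ vanishes on the support of $\mathcal G$. So it acts locally nilpotently and lowers the Hodge filtration [Sa1, 3.2.6]. Thus $\exp(\psi/\lambda)$ acts $\mathfrak S_n$-equivariantly on the Rees module $\bigoplus F_k\mathcal G\,\lambda^k$. It identifies $\operatorname{gr}\mathcal G$ with its translate by $d\psi$. The support of $\mathcal G[F]$ is therefore the translate $\theta_Q=d\varphi$, as required. ∎

### 5.2. Covectors

Write $E/s$ for the cokernel of $s$. The cotangent complex of $Y$, or of $Y^0$, at $(E,s)$ is $L=\operatorname{RHom}(E,(E/s)\otimes K)$. So a covector is a map $\bar\theta:E\to(E/s)\otimes K$. Locally it lifts to a Higgs field on $E$. Reduction modulo $s$ embeds $Y\times_{\mathrm{Bun}}\mathfrak H$ as a closed substack of $T^*Y$.

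At a point of $\mathcal H$, the complex $L$ has a filtration $L_{-1}\to L_0\to L$. Here $L_0$ is the complex of maps preserving $V$, and $L_{-1}=\operatorname{RHom}(Q,(V/s)\otimes K)$. By Serre duality, the cotangent complexes of $\mathcal H$ and $Y^0\times\mathrm{Coh}$ are $L/L_{-1}$ and $L_0/L_{-1}$. The homotopy fibre product of $L$ and $L_0/L_{-1}$ over $L/L_{-1}$ is $L_0$. Hence, over any base,
$$b^*\bar\theta_E=a^*(\bar\theta_V,\theta_Q)\iff\bar\theta_E\text{ restricts to }\bar\theta_V\text{ and induces }\theta_Q.\tag{5}$$

We also need Ackermann's pole placement formula. Let $\theta$ be an endomorphism of a free module with basis $s,\theta s,\dots,\theta^{r-1}s$, and let $\ell$ be the last coordinate. For a polynomial $\rho$ of degree less than $r$,
$$\det\big(y-\theta+s\otimes\ell\rho(\theta)\big)=\det(y-\theta)+\rho(y).$$
So exactly one endomorphism congruent to $\theta$ modulo $s$ has a given monic characteristic polynomial $f$, namely
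$$\theta-s\otimes\ell f(\theta).\tag{6}$$

Call a covector *cyclic* if $s,\theta s,\dots,\theta^{r-1}s$ are generically independent, where $\theta$ is a local lift. This does not depend on the lift.

**Lemma 5.2.** *The cyclic locus of $T^*Y^0$ is a reduced open point $\xi_0$ without automorphisms. The sheaf $\operatorname{gr}\mathcal W$ has length one there.*

*Proof.* The wedge of the $\theta^is$ is a nonzero map $K^{\binom r2}\to\det V$ between line bundles of equal degree. So it is an isomorphism.

By (6), there is a unique global lift $\theta$ with characteristic polynomial $y^r$. The $\theta^is$ then identify $(V,s,\bar\theta)$ uniquely with $y_0$ and its shift operator. This argument works in families.

Being open, $\xi_0$ is the generic point of the conormal to $y_0$. Now apply Lemma 3.1. ∎

### 5.3. The sheaf $\mathcal K[F]$

Let $\Gamma\subset T^*Y$ be the fibre of $Y\times_{\mathrm{Bun}}\mathfrak H$ over $f\in B$. It classifies line bundles $\mathcal E$ on $\Sigma$ with a nonzero section of $\mathcal E\otimes K^{1-r}$. Taking the divisor $D$ of this section identifies $\Gamma$ with $\Sigma^{(n)}$.

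**Proposition 5.3.** *The sheaf $\mathcal K[F]$ is a line bundle on $\Gamma$. In the family over $B^{\rm sm}$, we have $\mathcal K[\mathcal F]\cong\mathcal F^{(n)}\otimes\mathcal L$ for a line bundle $\mathcal L$ pulled back from $\mathrm{Bun}$.*

*Proof.* **Support.** By (H3), (5) and Lemma 5.1, a point $(E,s,\bar\theta)$ in the support has a $\bar\theta$-stable subsheaf $V$ of colength $n$, containing $s$, with $f(\theta_Q)=0$.

Suppose the covector is not cyclic. Let $T$ and $T_0$ be the quotients of $E$ and $V$ by the saturated span of the $\theta^is$. They are Higgs bundles of rank $k$, with $0<k<r$. The wedge of the first $r-k$ vectors $\theta^is$ shows that $\deg T_0\le\kappa\binom k2$.

The polynomial $f$ is irreducible of degree $r>k$, so $f(\theta_T)$ is injective. Since $T/T_0$ is a quotient of $Q$, the map $f(\theta_T)$ sends $T\otimes K^{-r}$ into $T_0$. Thus $T$ has slope less than $2r\kappa$. This contradicts $E\in\mathrm{Bun}$.

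So the covector is cyclic, and it restricts to $\xi_0$ on $V$. Every local lift $\theta$ satisfies $f(\theta)E\subset V$. Hence (6) defines a lift that is regular on $E$ and has characteristic polynomial $f$. These lifts are unique, so they glue.

Our point therefore lies in $\Gamma$. Moreover $V$ is the $\mathcal O_\Sigma$-span of $s$, and $Q$ has cycle $D$. So $\mathcal K_\Sigma$ is supported on the graph of $\Gamma\cong\Sigma^{(n)}$.

**Multiplicity.** The argument with (6) works over any base. So the scheme-theoretic locus in the correspondence (5) where $\bar\theta_V=\xi_0$ and $f(\theta_Q)=0$ maps isomorphically onto $\Gamma$. It has the expected dimension $n=\dim Y$.

Let $\Gamma^\circ$ be the open set where $D$ lies over $n$ distinct points of $C$. Over $\Gamma^\circ$, Lemmas 5.1 and 5.2 show that the sheaf being pulled back in (H3) is a line bundle on a smooth Lagrangian. The intersection has the expected dimension, so there is no higher Tor. Thus
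$$\mathcal K[F]|_{\Gamma^\circ}\cong F^{(n)}\otimes\omega_b.\tag{7}$$

By Proposition 4.1, $\mathcal K[F]$ is CM. It has generic length one along the smooth variety $\Gamma$, so it is a line bundle on $\Gamma$. By (4), $\mathcal K_\Sigma$ is a line bundle on the graph. These line bundles form a flat family over $B^{\rm sm}$, and so define a line bundle $\mathcal L$ on the relative $\Gamma$.

**The bundle $\mathcal L$.** Work in the family over $B^{\rm sm}$. Let $\Pi$ be the group of line bundles pulled back from $\mathrm{Bun}$, or equivalently from $Y$.

The group $\Pi$ contains the pullbacks from $C^{(n)}$. Indeed, $C^{(n)}$ is open in a vector bundle over the Picard stack of $C$, and the map to that stack is given by $\det E$. Since $V$ is constant, $\Pi$ also contains $\det H^0(Q\otimes U)$ for every fixed bundle $U$ on $C$. By duality on $\Sigma$, it contains $\det H^0(\mathcal O_D)$.

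On $\Gamma^\circ$ we have $\omega_b=\det\operatorname{Ext}^1(Q,V)^{-1}\otimes\omega_{\mathrm{Coh}}\otimes\omega_Y^{-1}$, and $\omega_{\mathrm{Coh}}$ is pulled back from $C^{(n)}$ there. So by (7), $\mathcal L$ agrees on $\Gamma^\circ$ with an element of $\Pi$.

The complement of $\Gamma^\circ$ consists of two prime divisors. The first is the diagonal, of class $\det H^0(\mathcal O_D)^{-2}$. The second is the closure of the locus where two distinct points of $D$ lie in one fibre of $S\to C$. It is irreducible because two such points impose independent linear conditions on $B$. It is the divisor of the determinant of $H^0(\mathcal O_{D'})\to H^0(\mathcal O_D)$, where $D'\in C^{(n)}$ is the image of $D$. Both classes lie in $\Pi$, so $\mathcal L\in\Pi$. ∎

## 6. The Poincaré sheaf and its quantization

**Proof of part 1 of the Theorem.** The sheaf $\mathcal K[\mathcal F]$ is flat over $M$. Over $B^{\rm sm}$ it is scheme-theoretically supported on $Y\times_{\mathrm{Bun}}\mathfrak H\times_BM$, so this holds everywhere.

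On the chart $Y'$, it is thus a maximal CM sheaf of rank one on the normal variety
$$\big(\mu^{-1}(0)\times_BM\big)\times(\mathbb C^m\setminus0).$$
In particular it is reflexive. The second factor contributes neither divisor classes nor units. Hence
$$\mathcal K[\mathcal F]\cong P\boxtimes\mathcal O\tag{8}$$
$G$-equivariantly, for a maximal CM sheaf $P$ on $\mathfrak H\times_BM$ that is flat over $M$.

The fibre of $F^{(n)}$ at $D$ is $\langle\mathcal O(D),F\rangle$, and $\mathcal O(D)=\mathcal E\otimes K^{1-r}$. The bundle $\langle K^{1-r},\mathcal F\rangle$ extends to the smooth variety $M$. So by Proposition 5.3, twisting $P$ by line bundles from $\mathrm{Bun}$ and $M$ gives the required extension $\overline P$. ∎

Let $\mathcal R$ be the Rees algebra of $\mathcal D_R(\Lambda^{e/r})$, with parameter $\lambda$. Put
$$\mathcal R_k=(\mathcal R\otimes_{\mathbb C[\lambda]}\mathcal O_{\mathbf M})/\lambda^k .$$
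Call a $G$-equivariant module *strongly equivariant* if the quantum moment map acts as $\lambda$ times the derivative of the $G$-action.

**Proposition 6.1.** *The sheaf $P$ has central weight $e$. It lifts to a compatible system of strongly equivariant $\mathcal R_k$-modules $P_k$, flat over $\mathcal O_{\mathbf M}/\lambda^k$.*

*Proof.* In (3), replace $F$ by the universal $\lambda$-connection, $\operatorname{gr}\mathcal K$ by the Rees module of $\mathcal K$, and the Koszul complex by the de Rham complex. Compute the direct image with an affine cover of $C^{(n)}$. This gives a complex of strongly equivariant modules on $Y'\times\mathbf M$, whose terms have no $\lambda$-torsion.

Modulo $\lambda$, its only cohomology is the sheaf (8). So modulo $\lambda^k$, its only cohomology is a flat lift $P_k'$ of (8).

Since $H^1(\mathbb C^m\setminus0,\mathcal O)=0$, the direct image of $P'_k$ along $\mathbb C^m\setminus0$ is a flat lift of $P\otimes\mathbb C[s_1,\dots,s_m]$. The coordinates $s_i$ have central weight $-1$. So the highest central weight is the weight $w$ of $P$, and its weight space $P_k$ is a flat lift of $P$.

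The operators $\lambda\partial_{s_i}$ raise the weight, so they kill $P_k$. Hence the moment map of $Y'$ acts on $P_k$ through that of $R$, and $P_k$ is strongly equivariant.

The centre of $G$ acts trivially on $R$ and with weight $r$ on $\Lambda$. Its quantum moment map is therefore $\lambda e$. Taking $k=2$ gives $w=e$. ∎

## 7. The weight condition

**Lemma 7.1.** *Let $\mathbb G_m$ act on a smooth variety with a fixed point $y$, and let $x_i$ be coordinates at $y$ of weights $-a_i$. Let $\mathcal N$ be a Hodge module with a compatible filtered $\mathbb G_m$-action whose derivative is $c-\sum a_ix_i\partial_i$. Then the weights of the derived fibre of $\operatorname{gr}\mathcal N$ at $(y,0)$ lie in $c+\sum_ia_i[0,1]$.*

*Proof.* We use induction on the dimension. Dimension zero is clear.

Let $\xi_1$ be the symbol of $\partial_1$. Filter the Koszul complex of $(x_1,\xi_1)$ on $\operatorname{gr}\mathcal N$ by the V-filtration along $x_1$. With $N^\alpha=\operatorname{gr}^F\operatorname{gr}_V^\alpha\mathcal N$, the graded piece of degree $\beta$ is
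$$N^\beta\otimes(x_1\wedge\xi_1)\longrightarrow(N^{\beta-1}\otimes x_1)\oplus(N^{\beta+1}\otimes\xi_1)\longrightarrow N^\beta .$$

By (H4), multiplication by $x_1$ makes the whole subcomplex $V^{>0}$ acyclic. Similarly, $\xi_1$ makes each graded piece with $\beta<-1$ acyclic. So only $\beta\in[-1,0]$ contributes.

Each term in degree $\beta$ has a finite filtration whose quotients are associated gradeds of Hodge modules on $\{x_1=0\}$. These satisfy the hypothesis with $c-a_1\beta$ in place of $c$. The claim follows by induction. ∎

Put $\Theta=\det R\Gamma(E)^r\otimes\Lambda^{-\chi(E)}$.

**Proposition 7.2.** *For every $F\in M$, the sheaf $P_F\otimes\Theta$ lies in $\mathbb T(d)_e$.*

*Proof.* Let $\nu$ fix $x\in\mu^{-1}(0)$. The sheaf has central weight $e$, so we may change $\nu$ by a central cocharacter. We may thus assume that $\nu$ also fixes a nonzero vector $s\in\mathbb C^m$. Let $a'_j$ be its weights on $\mathbb C^m$, and put $c=\frac er\operatorname{wt}_\nu\Lambda$.

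We claim that the weights of the derived fibre of $\mathcal K[F]$ at $(x,s,0)\in T^*Y'$ lie in
$$c+\textstyle\sum a_i[0,1]+\sum a'_j[0,1].$$
The failure locus of this condition is closed in $(T^*Y')^\nu\times M$ and invariant under scaling. So it suffices to treat a fixed $F$ and a point $x$ on the zero section. In that case $\mathcal K[F]$ is the associated graded of a twisted Hodge module on $Y$, and Lemma 7.1 applies.

By (8), this fibre is the fibre of $P_F$ tensored with $\bigwedge^\bullet\mathbb C^m$. Comparing extreme weights, we see that the weights of $P_F$ lie in $c+\sum a_i[0,1]$. Riemann–Roch gives $\sum a_i=-2\operatorname{wt}_\nu\Theta$. So twisting by $\Theta$ gives (1). ∎

From now on, $P$ denotes the restriction of $P\otimes\Theta$ to $\mathfrak M\times M$. It defines a $B$-linear functor
$$\Phi:D^b(M)\to\mathbb T(d)_e .$$

## 8. The Ext complex

Let $P^1,P^2$ be the two pullbacks of $P$ to $\mathfrak M\times M\times M$. Put
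$$\Psi=R\operatorname{pr}_{M\times M*}R\mathcal Hom(P^1,P^2).$$
Twists by line bundles on $\mathfrak M$ do not change $\Psi$.

The complex $\Psi$ is bounded below and has coherent cohomology, by (F1). Its derived fibre at $(F,F')$ is $\operatorname{RHom}(P_F,P_{F'})$. Both arguments are sheaves, so by (F6) this fibre lies in degrees $[0,2N]$. As $M\times M$ is smooth, $\Psi$ is locally a complex of vector bundles in those degrees.

The support $Z$ of $\Psi$ lies in $M\times_BM$. Over $B^{\rm sm}$, Mukai's duality for abelian schemes shows that $\Psi[2N]$ is a line bundle on the diagonal $\Delta$.

**Proposition 8.1.** *The complex $\Psi[2N]$ is a CM sheaf of pure dimension $2N$.*

*Proof.* By the acyclicity lemma, it suffices to prove $\dim Z\le2N$. We adapt the argument of [A].

Let $\mathcal Pic^0\to B$ be the stack of line bundles $\gamma$ of multidegree zero on spectral curves. It is smooth with irreducible fibres, and it acts on $\mathfrak M$. Over $B^{\rm sm}$, bilinearity of the Deligne pairing gives
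$$\mathrm{act}^*\overline P\cong\overline P\otimes\langle\gamma,\mathcal F\rangle.\tag{9}$$
The last factor extends to a line bundle over all of $B$, by the determinant-of-cohomology formula for the pairing.

Both sides of (9) are reflexive of rank one on the normal stack $\mathcal Pic^0\times_B\mathfrak M\times_BM$. The divisor of the isomorphism lies over $B\setminus B^{\rm sm}$, so it is pulled back from $\mathfrak M\times_BM$. The isomorphism is the identity at $\gamma=\mathcal O$, so this divisor is zero. Hence (9) holds over all of $B$.

Fix $b\in B$ and let $J_b=\operatorname{Pic}^0(\Sigma_b)$, which has dimension $N$. For $F\in M_b$, let $\delta_F\in\operatorname{Pic}(J_b)$ be the class of $\langle\gamma,F\rangle$.

Suppose $(F,F')\in Z$ lies over $b$. The fibre $\mathfrak M_b$ is cut out by a regular sequence, so some $W=\operatorname{Ext}^i_{\mathfrak M_b}(\overline P_F,\overline P_{F'})$ is nonzero. It is finite-dimensional. By (9) and flat base change,
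$$W\otimes\mathcal O_{J_b}\cong W\otimes\delta_F^{-1}\delta_{F'}.$$
Taking determinants shows that $\delta_F^{-1}\delta_{F'}$ is torsion.

Write $\Sigma_b=\sum m_i\Sigma_i$. Let $\rho:J_b\to A=\prod\operatorname{Pic}^0(\widetilde\Sigma_i)$ be pullback to the normalizations. It is surjective with connected affine kernel. The kernel of $\rho^*$ on Picard groups comes from characters of $\ker\rho$, so it is countable.

The class $\delta_F$ depends only on the class of $F$ in the Grothendieck group of coherent sheaves on $\Sigma_b$. Dévissage to the curves $\widetilde\Sigma_i$ gives
$$\delta_{\gamma\otimes F}\,\delta_F^{-1}=\rho^*\phi(\rho(\gamma)),$$
where $\phi:A\to A^\vee$ is $m_i$ times the autoduality isomorphism on the $i$-th factor. This is an isogeny. So the set of $\gamma$ for which the left side is torsion has countable image in $A$.

Let $Z_F=\{F':(F,F')\in Z\}$. The last two paragraphs show that each fibre of the action map $J_b\times Z_F\to M_b$ has countable image in $A$. Such a fibre embeds in $J_b$, so it has dimension at most $N-\dim A$. As $\dim J_b=\dim M_b$, we get $\dim Z_F\le N-\dim A$.

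By (F3), the part of $Z$ where $\dim A=a$ has dimension at most $a+N+(N-a)=2N$. ∎

This bound does not exclude components of $Z$ lying over the discriminant. We exclude them by deformation.

**Proposition 8.2.** *The sheaf $\Psi[2N]$ is a line bundle on $\Delta$.*

*Proof.* **Step 1: deforming $\Psi$.** We omit $\Theta$ and use the modules $P_k$ of Proposition 6.1.

Let $W$ be an equivariant vector bundle on $R\times\mathbf M$ of central weight $e$. Let $I(W)$ be the largest strongly equivariant quotient of $\mathcal R_k\otimes W$. It is the zeroth homology of a Chevalley complex for $\mathfrak{sl}_m$, which reduces modulo $\lambda$ to the Koszul complex of $\mu$. By (F1), $I(W)$ is a flat lift of the pullback of $W$ to $\mu^{-1}(0)\times M$.

Choose a resolution $I(W_\bullet)\to P_k$. By flatness, it reduces to such a resolution modulo every smaller power of $\lambda$.

The algebra $\mathcal R_k$ is a nilpotent thickening of a commutative algebra, so its modules localize on $T^*R\times M$. Pull back $I(W_\bullet)$ and $P_k$ along the two projections of $\mathbf M\times_{\mathbb A^1}\mathbf M$, and take $G$-invariant homomorphisms over the semistable locus. This gives a complex of sheaves on $\overline M\times M\times M$ with terms $(W_i^\vee\otimes P_k)^G$.

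The good quotient map is affine and $G$ is reductive. So the terms of this complex are flat over $\mathbb C[\lambda]/\lambda^k$, and the $I(W)$ are projective locally on the quotient. In particular, the complex is independent of the resolution up to quasi-isomorphism.

Let $\Psi_k$ be its derived direct image on $(\mathbf M\times_{\mathbb A^1}\mathbf M)/\lambda^k$. Then $\Psi_1=\Psi$. By Proposition 8.1 and induction on $k$, the complexes $\mathcal S_k=\Psi_k[2N]$ are coherent sheaves. They form a compatible system, flat over $\mathbb C[\lambda]/\lambda^k$.

Let $\boldsymbol\Delta_k$ be the diagonal modulo $\lambda^k$. Derived restriction to it identifies $\mathcal Tor_{2N}(\mathcal O_{\boldsymbol\Delta_k},\mathcal S_k)$ with the sheaf of relative endomorphisms of $P_k$. This sheaf contains the scalars $\mathcal O_{\boldsymbol\Delta_k}$. Therefore
$$\text{the annihilator of }\mathcal S_k\text{ vanishes on }\boldsymbol\Delta_k.\tag{10}$$

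**Step 2: algebraization.** Fix $F\in M$ and put $U=\operatorname{Spec}\widehat{\mathcal O}_{\mathbf M,F}$, which has dimension $2N+1$. Base change the first factor to $U$. The supports of the $\mathcal S_k$ are proper over the first factor.

By Grothendieck's existence theorem, the $\mathcal S_k$ come from a coherent sheaf $\mathcal S$ on $U\times_{\mathbb A^1}\mathbf M$ with support proper over $U$. This sheaf has no $\lambda$-torsion. So it is CM, and each component of its support has dimension $2N+1$ and meets $\{\lambda\ne0\}$.

By (F4) and properness, the support is finite over $U\cap\{\lambda\ne0\}$. Each component is therefore generically finite over its image. By dimension, each component surjects onto $U$.

Let $\eta$ be the generic point of the divisor $\{\lambda=0\}\subset U$. It lies over $B^{\rm sm}$, so the fibre of $\mathcal S$ over $\eta$ has length one. By Nakayama's lemma, $\mathcal S$ has rank at most one over the generic point of $U$. So its support has only one component.

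By (10), this component is the diagonal. Setting $\lambda=0$ and varying $F$ gives $Z=\Delta$. A CM sheaf of generic length one along the smooth variety $\Delta$ is a line bundle on it. ∎

## 9. End of the proofs

**Proof of part 2 of the Theorem.** The canonical bundle of $M$ is trivial. By Grothendieck duality, $\Phi$ has the right adjoint
$$\Phi^R(A)=R\operatorname{pr}_{M*}R\mathcal Hom(P,A)[2N].$$
This complex has coherent cohomology by (F1), and it is bounded by (F6).

The functor $\Phi^R\Phi$ has kernel $\Psi[2N]$. By Proposition 8.2, it is tensor product with a line bundle, and the unit of the adjunction is a section of that line bundle. The section is nonzero at every $F$, because $\Phi(\mathcal O_F)=P_F\ne0$. So $\Phi$ is fully faithful.

By the duality in (F6), the image of $\Phi$ and the kernel of $\Phi^R$ are orthogonal in both directions. Since $\mathbb T(d)_e$ is indecomposable, the kernel is zero. ∎

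**Proof of the Corollary.**

(a) This is the case $\gcd(r,d)=1$ of the Theorem.

(b) The central component of the moment map vanishes. So the derived semistable Higgs stack is $\mathfrak M\times\operatorname{Spec}\mathbb C[\epsilon]$, with $\epsilon$ in degree $-1$. Its coherent complexes are the $\mathbb C[\epsilon]$-modules in the dg-category $D^b(\mathfrak M)$, and the weight condition depends only on the underlying object.

Apply the Theorem with $(d,e)=(\chi,w)$ and pass to $\mathbb C[\epsilon]$-modules. This identifies $\operatorname{Coh}(\mathrm{Higgs}(w)^{\rm ss})_{-\chi}$ with the quasi-BPS category of the derived stack, in degree $\chi$ and weight $w$.

By [PT2] and [T3], the category $\operatorname{IndL}(\mathrm{Higgs}(\chi))_w$ is compactly generated. Its compact objects have a semiorthogonal decomposition into products of quasi-BPS categories, indexed by partitions of $(r,\chi,w)$ with all $w_i/r_i=w/r$ and with $\chi_i/r_i$ strictly decreasing. Since $\gcd(r,w)=1$, only the trivial partition occurs. Ind-completion gives (b).

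(c) If $w$ is prime to $r$, this is the Theorem. If $\chi$ is prime to $r$, the Theorem and (a) give
$$\mathbb T(w)_{-\chi}\simeq D^b(M_{-\chi})\simeq D^b(M_\chi)\simeq\mathbb T(\chi)_w .$$

(d) Let $d'=d+d_0$ be the degree of $\mathcal E$ on the spectral curve. Then $d'\equiv d\pmod r$. Regard $\overline P$ as a sheaf on $M_d\times_B\mathfrak M_e$, of central weight $d'$ in the second variable. It gives an equivalence $\operatorname{QCoh}(\mathfrak M_e)_{-d'}\simeq\operatorname{QCoh}(M_d)$.

Let $J$ be the Jacobian of $C$, with line bundles rigidified at $p$. It acts on $\mathfrak M_e$. Over $B^{\rm sm}$, for $\gamma\in J$,
$$\langle\mathcal E,\mathcal F\otimes\gamma\rangle\cong\langle\mathcal E,\mathcal F\rangle\otimes\langle\operatorname{Nm}\mathcal E,\gamma\rangle .$$
This isomorphism extends over $B$ exactly as (9) does. Its cocycle condition holds by density.

So the equivalence intertwines translation by $J$ with tensor product by the pullback of the Poincaré bundle of $J$ along the smooth map
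$$q:M_d\to J,\qquad \mathcal E\mapsto(\operatorname{Nm}\mathcal E)(-d'p).$$

Restrict to the trace-free part of $B$ and take $J$-equivariant objects. On the right, Mukai duality for $J$ gives the sheaves on the trace-free part of $q^{-1}(0)$, which is $\check M_d$.

On the left we get the sheaves of weight $-d'$ on a $\mathbb G_m$-gerbe over $\hat M_e$. The fibre at $p$ of the universal bundle has weight one on this gerbe. So the gerbe has class $\alpha$, and $\alpha^r=1$. Passing to compact objects proves (d). ∎
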